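\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Restricted projections for spread-out measures]{Restricted projection and polynomial sum-product theorems for spread-out measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\spt}{\operatorname{spt}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
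\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
I prove that the restricted projection theorem of Gan, Guo and Wang remains true when Lebesgue measure on the parameter interval is replaced by any spread-out measure, for instance by an Ahlfors regular measure of arbitrarily small positive dimension. This holds in every dimension and for every rank. For projections to lines, the curve can be replaced by any non-degenerate manifold. One consequence is a lossless polynomial $ABC$ sum-product theorem for Katz-Tao sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{restricted projection problem} asks which families of linear maps are rich enough to preserve the dimension of every set. A model case is the \emph{polynomial $ABC$ sum-product problem}: given $A_0,\ldots,A_{d-1},C\subset\R$, is
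\[ A_0+cA_1+\ldots+c^{d-1}A_{d-1} \]
as large as it can be for some $c\in C$? The case $d=2$ is the setting of the $ABC$ theorems of Orponen and Shmerkin \cite{OS} and Orponen \cite{Or}.

A curve $\gamma\in C^d([0,1],\R^d)$ is \emph{non-degenerate} if $\gamma(\theta),\gamma'(\theta),\ldots,\gamma^{(d-1)}(\theta)$ are linearly independent for all $\theta$. For $1\le m\le d-1$, write
\[ \Pi^m_\theta(w):=\big(w\cdot\gamma(\theta),\,w\cdot\gamma'(\theta),\ldots,w\cdot\gamma^{(m-1)}(\theta)\big),\qquad w\in\R^d. \]
Up to a linear isomorphism, this is the orthogonal projection to the $m$-dimensional osculating space of $\gamma$. The sums above arise from $m=1$ and $\gamma(c)=(1,c,\ldots,c^{d-1})$. For smooth non-degenerate $\gamma$ and Borel $K\subset\R^d$, Gan, Guo and Wang \cite{GGW} proved that
\begin{equation}\label{marstrand} \Hd\Pi^m_\theta(K)=\min\{\Hd K,m\} \end{equation}
for Lebesgue almost every $\theta$. The case $d=3$ had been conjectured by F\"assler and Orponen \cite{FO}.

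In sum-product problems the parameter set is a fractal, so one wants \eqref{marstrand} for singular measures. A Frostman condition is not enough, even for $d=2$, by the examples of Kaufman and Mattila \cite{KM}. The following condition, due to Orponen and Shmerkin \cite{OS2}, excludes those examples.

\begin{definition}[Spread-out measure]\label{d:spread}
Let $E\subset\R^n$, $\theta\in E$ and $\beta\in(0,1]$. A dyadic number $r\le1$ is a \emph{$\beta$-singular scale for $(E,\theta)$} if $E\cap B(\theta,r)$ lies in the open $\beta r$-neighbourhood of an affine hyperplane (a point, if $n=1$). A Borel probability measure $\nu$ on $[0,1]^n$ is \emph{spread out} if there are $\beta,C>0$ with the following property. If $\delta>0$, $k\ge0$, and $E$ is a Borel set each of whose points has at least $k$ $\beta$-singular scales in $[\delta,1]$, then $\nu(E)\le C2^{-\beta k}$.
\end{definition}

Uniformly perfect measures on $[0,1]$ are spread out \cite[Section 6.1]{OS2}. This includes Ahlfors $s$-regular measures for every $s>0$. Self-similar measures on $[0,1]^n$ which are not supported on a hyperplane are also spread out \cite[Corollary 4.4]{CSWZ}.

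Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} recently proved \eqref{marstrand} for $d=2$ and $\nu$-almost every $\theta$, whenever $\nu$ is spread out. Their results in higher dimensions require the measure to be spread out \emph{in the Grassmannian}. This fails for the measures considered here: for $d\ge3$, a $C^2$ curve in projective space stays $O(r^2)$-close to a hyperplane in each $r$-ball, so all small scales are singular. They also point out that the known arguments for curves depend on smoothness, with no evident extension to other measures. Our first result is such an extension.

\begin{thm}\label{t:curve}
Let $\gamma\colon[0,1]\to\R^d$ be a non-degenerate curve, let $1\le m\le d-1$, and let $\nu$ be a spread-out measure on $[0,1]$. Then, for every Borel set $K\subset\R^d$,
\[ \Hd\Pi^m_\theta(K)=\min\{\Hd K,m\}\qquad\text{for $\nu$-almost every }\theta. \]
\end{thm}

For projections to lines, we can allow any number of parameters.

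\begin{thm}\label{t:manifold}
Let $k\ge1$ and $\gamma\in C^{k+1}([0,1]^n,\R^N)$. Assume that the partial derivatives of $\gamma$ of orders $0,\ldots,k$ span $\R^N$ at every point. Let $\nu$ be a spread-out measure on $[0,1]^n$. Then, for every Borel set $K\subset\R^N$,
\[ \Hd\{w\cdot\gamma(\theta):w\in K\}=\min\{\Hd K,1\}\qquad\text{for $\nu$-almost every }\theta. \]
\end{thm}

\begin{remark}
If $\gamma$ is real analytic near $[0,1]^n$, the spanning hypothesis holds for some $k$ exactly when the image of $\gamma$ spans $\R^N$. That condition is clearly necessary for the conclusion. So, for analytic families of projections to lines and spread-out measures, the linear obstruction is the only one.
\end{remark}

\begin{remark}
Let $\Gamma\colon[0,1]^n\to\R^N$ be real analytic, with image not contained in an affine hyperplane. Apply Theorem \ref{t:manifold} to $\gamma=(1,-2\Gamma)$ and the set $\{(|w|^2,w):w\in K\}$. It follows that the pinned distance set $\{|w-\Gamma(\theta)|:w\in K\}$ has dimension $\min\{\Hd K,1\}$ for $\nu$-almost every $\theta$. The pins may form a Cantor set of arbitrarily small dimension on a curve or a sphere.
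\end{remark}

The method also applies to measures which are not spread out but are \emph{exact dimensional}, meaning that $\log\nu(B(\theta,r))/\log r$ tends to a constant $s$ as $r\to0$, for $\nu$-almost every $\theta$. Write $[y]:=\min\{1,\max\{0,y\}\}$. Given $t\in[0,d]$ and $s\in(0,1]$, choose $z\in\R$ with $\sum_{i=0}^{d-1}[z-is]=t$, and define
\begin{equation}\label{Phi} \Phi_m(t,s):=\sum_{i=0}^{m-1}[z-is]. \end{equation}
Each summand is non-decreasing in $z$. Hence $\Phi_m$ is well defined and $1$-Lipschitz in $t$. For example,
\[ \Phi_m(t,1)=\min\{t,m\}\quad\text{and}\quad\Phi_1(t,s)=\min\Big\{1,\ \min_{1\le k\le d}\Big(\frac tk+\frac{(k-1)s}{2}\Big)\Big\}. \]

\begin{thm}\label{t:exact}
Let $\gamma$, $m$ and $K$ be as in Theorem \ref{t:curve}, and let $\nu$ be an exact dimensional probability measure on $[0,1]$ of dimension $s>0$. Then $\Hd\Pi^m_\theta(K)\ge\Phi_m(\Hd K,s)$ for $\nu$-almost every $\theta$.
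\end{thm}

All three theorems follow from one $\delta$-discretised statement, in which linearity plays no role. We write $D^i\phi\in\R^{n^i}$ for the tensor of partial derivatives of order $i$, and $|H|_\delta$ for the number of dyadic $\delta$-cubes meeting $H$.

\begin{definition}[Cinematic family]\label{d:cinematic}
Let $W\subset[0,1]^N$ be compact and $d\ge2$. Functions $f_w\in C^d([0,1]^n)$, $w\in W$, form a \emph{cinematic family of order $d$} if there is $L\ge1$ such that every difference $\phi=f_w-f_{w'}$ satisfies
\begin{equation}\label{cinematic} L^{-1}|w-w'|\le\sum_{i=0}^{d-1}|D^i\phi(\theta)|\le\sum_{i=0}^{d}|D^i\phi(\theta)|\le L|w-w'|,\qquad\theta\in[0,1]^n. \end{equation}
We then put $\Pi^m_\theta(w):=(f_w(\theta),Df_w(\theta),\ldots,D^{m-1}f_w(\theta))$.
\end{definition}

\begin{thm}\label{t:main}
Let $\{f_w\}_{w\in W}$ be a cinematic family of order $d$. Let $s\in(0,1]$ and let $\nu$ be a Borel probability measure on $[0,1]^n$ satisfying one of the following:
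\begin{itemize}
\item[(S)] $\nu$ is spread out, and $s=1$;
\item[(R)] $n=1$, and for each $\xi>0$ one has $\nu(B(\theta,r))\lesssim_\xi r^{s-\xi}$ and $|\spt\nu|_r\lesssim_\xi r^{-s-\xi}$ for all $\theta$ and all dyadic $r\le1$.
\end{itemize}
For every $1\le m\le d-1$, $t\in(0,d]$ and $\eta>0$, there are $\epsilon,\delta_0>0$ such that the following is true for all dyadic $\delta\le\delta_0$. Let $\mu\ne0$ be a Borel measure on $W$ with
\[ \mu(B(w,r))\le r^t,\qquad w\in\R^N,\ \delta\le r\le1. \]
Let $G\subset W\times[0,1]^n$ be a Borel set with $(\mu\times\nu)(G)\ge\delta^\epsilon\mu(W)$. Then, for some $\theta$,
\begin{equation}\label{conclusion} |\{\Pi^m_\theta(w):(w,\theta)\in G\}|_\delta\ge\delta^{\eta-\Phi_m(t,s)}\mu(W). \end{equation}
\end{thm}

The mass $\mu(W)$ may be small, so Theorem \ref{t:main} covers Katz-Tao sets as well as Frostman sets. Recall that $A\subset\delta\Z$ is a \emph{Katz-Tao $(\delta,\alpha)$-set} if $|A\cap B(x,r)|\le(r/\delta)^\alpha$ for all $x\in\R$ and $r\ge\delta$.

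\begin{cor}\label{c:ABC}
Let $\nu$ be a spread-out measure on $[0,1]$, let $\eta>0$, and let $\alpha_0,\ldots,\alpha_{d-1}\ge0$ have sum at most $1$. There is $\epsilon>0$ such that the following is true for all small dyadic $\delta$. Let $A_i\subset\delta\Z\cap[0,1]$ be non-empty Katz-Tao $(\delta,\alpha_i)$-sets, and $\mathbf A:=A_0\times\cdots\times A_{d-1}$. Then every $c$ outside a set of $\nu$-measure at most $\delta^\epsilon$ satisfies
\[ |\{a_0+ca_1+\ldots+c^{d-1}a_{d-1}:a\in G\}|_\delta\ge\delta^\eta|\mathbf A|,\qquad G\subset\mathbf A,\ |G|\ge\delta^\epsilon|\mathbf A|. \]
\end{cor}

Up to the factor $\delta^\eta$, this is the trivial upper bound. In contrast to \cite{Or}, no lower bound on the cardinalities is needed. The price is the stronger hypothesis on the set of parameters.

\subsection{Related work}
For $d=3$ and Lebesgue measure, \eqref{marstrand} is due to K\"aenm\"aki, Orponen and Venieri \cite{KOV} (a circular curve, $m=1$), Pramanik, Yang and Zahl \cite{PYZ} and Gan, Guth and Maldague \cite{GGM} ($m=1$), and Gan, Guo, Guth, Harris, Maldague and Wang \cite{GGGHMW} ($m=2$). Definition \ref{d:cinematic} is a higher order variant of the one in \cite{PYZ}. Estimates for Frostman measures of parameters, and for the associated Furstenberg sets, can be found in \cite{PYZ,GGM,FLO,GHORT,Xie}. Because of the examples in \cite{KM}, such estimates cannot give \eqref{marstrand} for all $K$ when $\Hd\spt\nu<1$.

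The closest earlier results are those of \cite{OS2,CSWZ}. Theorem \ref{t:curve} for $d=2$, Theorem \ref{t:manifold} for $\gamma(\theta)=(1,\theta)$, and Corollary \ref{c:ABC} for $d=2$ are contained in \cite{CSWZ}. Theorem \ref{t:exact} for $d=2$ follows from the Furstenberg set theorem of Ren and Wang \cite{RW}. These two works are the deep inputs to our proof, and we quote what we need as Theorem \ref{t:input}. Neither \cite{GGW} nor decoupling is used.

The conclusions of Theorems \ref{t:curve} and \ref{t:manifold} are optimal. I do not prove that Theorem \ref{t:exact} is sharp in its class, and the argument does not treat general Frostman measures $\nu$.

\subsection{Proof and paper outline}
A sequence of counterexamples to Theorem \ref{t:main} produces a submodular Lipschitz function $h(u_0,\ldots,u_{d-1})$. It records the information gained about $w$ from knowing $D^if_w(\theta)$ up to an error $\delta^{u_i}$, for each $i$.

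Suppose that one of the gaps $u_{j-1}-u_j$ is strictly larger than the others. On parameter cubes of side $\delta^{u_{j-1}-u_j}$, the derivatives of orders $j-1$ and $j$ then behave like the value and the slope of an affine function. Theorem \ref{t:input} turns this into a differential inequality between $\partial_{j-1}h$ and $\partial_jh$.

The inequalities for different $j$ hold in disjoint regions, and the main task is to combine them. Submodularity forces the mixed derivatives of $h$ to be integrable along certain planes in the common boundary of these regions (Lemma \ref{l:trace}). So all the inequalities hold there simultaneously, up to small errors. A minimum principle (Proposition \ref{p:min}) then bounds $h$ from below by its values on the diagonal, where the hypothesis on $\mu$ applies.

Some ingredients have well-known precedents. Linearising at small scales is the basis of the local entropy averages of Hochman and Shmerkin \cite{HS}. Boxes adapted to a flag, together with submodularity, appear in the multislicing method of B\'enard and He \cite{BH}. The argument at a minimum point is modelled on the comparison principle for viscosity solutions \cite{CL}.

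Section \ref{s:prelim} collects preliminaries, and Section \ref{s:aux} proves the minimum principle. Theorem \ref{t:main} is proved in Section \ref{s:proof}, and the other results are deduced in Section \ref{s:deduce}.

\section{Preliminaries}\label{s:prelim}

Let $\cD_\rho$ denote the dyadic $\rho$-cubes in the unit cube of the relevant dimension. Inside formulas, a cube stands for its lower left corner. Scales of the form $\delta^a$ are rounded down to dyadic numbers without comment, which only affects constants.

\subsection{Frostman and spread-out sets}
A non-empty set $P$ is a \emph{Frostman $(\rho,T,C)$-set} if $|P\cap B(x,r)|_\rho\le Cr^T|P|_\rho$ for all $x$ and all $r\ge\rho$. A non-empty family $\cJ\subset\cD_\rho$ is \emph{$(\rho,\beta,C)$-spread out} if $|\cJ'|\le C2^{-\beta k}|\cJ|$ whenever $\cJ'\subset\cJ$ and every $\theta\in\cup\cJ'$ has at least $k$ $\beta$-singular scales for $(\cup\cJ',\theta)$ in $[\rho,1]$. Both properties pass to subfamilies of relative size $c$, with $C/c$ in place of $C$.

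\begin{thm}\label{t:input}
Let $n\ge1$, $T,\eta>0$ and $\beta,s\in(0,1]$. There is $\epsilon>0$ such that the following is true for all small dyadic $\rho$. Let $P$ be a Frostman $(\rho,T,\rho^{-\epsilon})$-set of dyadic $\rho$-cubes in $[0,1)\times[0,1)^n$. For each $p=(p',p'')\in P$, let $\Theta(p)$ be a family of $M\ge1$ dyadic $\rho$-cubes in $[0,1)^n$. Put
\begin{equation}\label{F} F:=\{(\vartheta,\,p'+p''\vartheta):p\in P,\ \vartheta\in\Theta(p)\}. \end{equation}
\begin{itemize}
\item[(a)] If $T\le1$ and each $\Theta(p)$ is $(\rho,\beta,\rho^{-\epsilon})$-spread out, then $|F|_\rho\ge\rho^{\eta-T}M$.
\item[(b)] If $n=1$, $T\le2$, and each $\Theta(p)$ is a Frostman $(\rho,s,\rho^{-\epsilon})$-set, then $|F|_\rho\ge\rho^{\eta-\min\{T,(T+s)/2,1\}}M$.
\end{itemize}
\end{thm}

After reflecting $P$, part (a) is \cite[Theorem 1.6]{CSWZ} for hyperplanes in $\R^{n+1}$, and part (b) is \cite[Theorem 4.1]{RW}. The following extension is only needed when $n>1$.

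\begin{lemma}\label{l:vector}
For each $A\ge1$, Theorem \ref{t:input}(a) also holds when $P$ consists of cubes in $[0,1)^A\times[0,1)^{A\times n}$, with $p''$ regarded as an $A\times n$ matrix.
\end{lemma}

\begin{proof}
For a row vector $\ell\in[0,1]^A$, let $q_\ell(p):=(\ell p',\ell p'')\in\R^{1+n}$. If $p\ne0$, the set of $\ell$ with $|q_\ell(p)|\le\sigma$ has measure $\lesssim\sigma/|p|$. Since $T\le1$,
\[ \int\frac1{|P|^2}\sum_{p,\bar p\in P}\frac{d\ell}{(\rho+|q_\ell(p-\bar p)|)^{T}}\lesssim\frac{\log(1/\rho)}{|P|^2}\sum_{p,\bar p\in P}\frac1{(\rho+|p-\bar p|)^{T}}\lesssim\rho^{-\epsilon}\log^2(1/\rho). \]
By Chebyshev's inequality, there are $\ell$ and a subset containing half of $P$ whose normalised counting measure, pushed forward by $q_\ell$, gives mass $\lesssim\rho^{-2\epsilon}\sigma^T$ to every ball of radius $\sigma\ge\rho$. By the discrete Frostman lemma \cite[Proposition 3.9]{Or2}, $q_\ell(P)$ therefore contains a $\rho$-separated Frostman $(\rho,T,\rho^{-3\epsilon})$-set.

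Assign to each of its points the family $\Theta(p)$ of one preimage $p$. Dilate the set by a constant, round to the $\rho$-grid, and apply Theorem \ref{t:input}(a). The resulting set \eqref{F} lies within $O(\rho)$ of a Lipschitz image of $F$, because $\ell(p'+p''\vartheta)=\ell p'+(\ell p'')\vartheta$. This proves the lemma, after decreasing $\epsilon$.
\end{proof}

Next we check that the hypotheses (S) and (R) survive localisation. In case (S), let $\beta,C$ be the constants from Definition \ref{d:spread}.

\begin{lemma}\label{l:local}
Assume (S) or (R). Let $x,r>0$ and $\epsilon\in(0,1)$, and let $\Delta\sim\delta^x$ and $\rho=\delta^r$ be dyadic. For small $\delta$, there is a collection of pairwise disjoint families $\cJ\subset\cD_{\rho\Delta}$, called \emph{good}, such that:
\begin{itemize}
\item[(i)] the cubes of a good family lie in one cube $I\in\cD_\Delta$, and have equal positive $\nu$-measure up to a factor $2$;
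\item[(ii)] after rescaling $I$ to $[0,1)^n$, a good family is $(\rho,\beta,\rho^{-\epsilon})$-spread out in case (S), and a Frostman $(\rho,s,\rho^{-\epsilon})$-set in case (R);
\item[(iii)] the good families cover everything except a set of $\nu$-measure at most $\rho^{\epsilon/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases hyperplanes are $\nu$-null, so we may ignore the boundary of $[0,1]^n$. Discard the cubes $J\in\cD_{\rho\Delta}$ with $\nu(J)\le(\rho\Delta)^{n+1}$, whose total measure is at most $\rho$. Sort the others by their ancestor $I\in\cD_\Delta$ and by the dyadic size of $\nu(J)$. There are $O(\log(1/\delta))$ possible sizes. The resulting families satisfy (i), and we call them good if they satisfy (ii).

Assume (S). A family $\cJ$ which is not good has a subfamily $\cJ'$ and an integer $k\lesssim\log(1/\delta)$ such that
\[ \nu(\cup\cJ)\le2\rho^\epsilon2^{\beta k}\nu(\cup\cJ'), \]
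and each point of $\cup\cJ'$ has at least $k$ singular scales in $[\rho\Delta,\Delta]$. Group these families by $k$, by the size class, and by the residue of $I/\Delta$ modulo $3\Z^n$. Within a group the cubes $I$ are $2\Delta$-separated. Hence the union of the sets $\cup\cJ'$ still has $k$ singular scales at each of its points, and so has measure at most $C2^{-\beta k}$. The families in one group thus have total measure at most $2C\rho^\epsilon$. There are $O(\log^2(1/\delta))$ groups, and (iii) follows.

Assume (R). The families with $\nu(\cup\cJ)\le\Delta^s\rho^{\epsilon/2}$ have total measure at most $\delta^{-o(1)}\rho^{\epsilon/2}$, by the covering bound for $\spt\nu$. For any other family, the proportion of its cubes meeting an interval of radius $\sigma\Delta$, $\sigma\ge\rho$, is at most $\delta^{-o(1)}(\sigma\Delta)^s/(\Delta^s\rho^{\epsilon/2})\le\rho^{-\epsilon}\sigma^s$. So it is good.
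\end{proof}

\subsection{Partitions}
We write $\cP(w)$ for the atom of a partition $\cP$ containing $w$. Two partitions are \emph{comparable} if each atom of either one meets $O(1)$ atoms of the other.

\begin{lemma}\label{l:partitions}
Let $\bar\mu$ be a probability measure, and let $\cP,\cQ,\mathcal R$ be finite measurable partitions.
\begin{itemize}
\item[(i)] If each atom of $\cP$ meets at most $k$ atoms of $\cQ$, then $\displaystyle\int\frac{\bar\mu(\cP(w))}{\bar\mu(\cQ(w))}\,d\bar\mu(w)\le k$.
\item[(ii)] If $\cP$ and $\cQ$ refine $\mathcal R$, then $\displaystyle\int\frac{\bar\mu(\cP(w))\,\bar\mu(\cQ(w))}{\bar\mu(\cP(w)\cap\cQ(w))\,\bar\mu(\mathcal R(w))}\,d\bar\mu(w)\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
The first integral is $\sum_P\bar\mu(P)\sum_Q\bar\mu(P\cap Q)/\bar\mu(Q)$, and each inner sum has at most $k$ non-zero terms, all at most $1$. The second is at most $\sum_R\bar\mu(R)^{-1}\sum_{P,Q\subset R}\bar\mu(P)\bar\mu(Q)=1$. Null atoms are omitted throughout.
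\end{proof}

\subsection{Boxes in a cinematic family}
Subtracting one member of the family from all the others, we may assume that $\|f_w\|_{C^d}\lesssim1$. For $u=(u_0,\ldots,u_{d-1})\in[0,1]^d$, let $\cQ^\theta_u$ be the partition of $W$ in which $w,w'$ share an atom if, for each $i$, the tensors $D^if_w(\theta)$ and $D^if_{w'}(\theta)$ lie in the same dyadic cube of side $\delta^{u_i}$. The \emph{gaps} of $u$ are
\[ x_j(u):=u_{j-1}-u_j,\qquad1\le j\le d-1. \]
We call $u$ \emph{ordered} if all its gaps are non-negative.

\begin{lemma}\label{l:box}
Let $x\ge0$. Assume that all the gaps of $u$ are at most $x$, and that $u_{d-1}\le x+\min_iu_i$. Let $|\theta-\theta'|\lesssim\delta^x$. If $w,w'$ share an atom of $\cQ^\theta_u$, then $\phi=f_w-f_{w'}$ satisfies
\[ |D^i\phi(\theta')|\lesssim\delta^{u_i}\quad(0\le i\le d-1)\qquad\text{and}\qquad\|D^d\phi\|_\infty\lesssim\delta^{\min_iu_i}. \]
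In particular, $\cQ^\theta_u$ and $\cQ^{\theta'}_u$ are comparable.
\end{lemma}

\begin{proof}
By \eqref{cinematic}, $\|D^d\phi\|_\infty\lesssim|w-w'|\lesssim\delta^{\min u_i}\le\delta^{u_{d-1}-x}$. Taylor's formula gives
\[ |D^i\phi(\theta')|\lesssim\sum_{l=i}^{d-1}\delta^{u_l+(l-i)x}+\delta^{u_{d-1}+(d-1-i)x}\lesssim\delta^{u_i}.\qedhere \]
\end{proof}

\section{An auxiliary proposition}\label{s:aux}

This section concerns Lipschitz functions only. Let $\e_i$ be the coordinate vectors and $\mathbf1:=(1,\ldots,1)$. A function $h$ is \emph{submodular} if
\[ h(u\vee v)+h(u\wedge v)\le h(u)+h(v), \]
where the maximum and minimum are taken coordinatewise. Then $\partial_ih(u)\ge\partial_ih(v)$ whenever $u\le v$, $u_i=v_i$, and both derivatives exist. If $h$ is smooth, then $\partial_i\partial_lh\le0$ for $i\ne l$.

\begin{definition}\label{d:sorted}
A function $h\colon[0,1]^d\to\R$ is \emph{$s$-sorted} if the implication
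\begin{equation}\label{sorted} \partial_jh(u)>0\quad\Longrightarrow\quad\partial_{j-1}h(u)\ge\min\{1,\partial_jh(u)+s\} \end{equation}
holds whenever $u$ is ordered, $0<u_j<u_{j-1}<1$, the gap $x_j(u)$ is strictly larger than all the other gaps, and $h$ is differentiable at $u$ as a function of $(u_{j-1},u_j)$.
\end{definition}

Let $\cU$ be the compact set of ordered $u\in[0,1]^d$ whose gaps are \emph{unimodal}, that is, $x_1(u)\le\ldots\le x_l(u)\ge\ldots\ge x_{d-1}(u)$ for some $l$.

\begin{proposition}\label{p:min}
Let $h\colon[0,1]^d\to\R$ be Lipschitz, submodular and $s$-sorted. Let $\lambda\in(0,1)^d$ satisfy $\lambda_{j-1}<\lambda_j+s$ for $1\le j\le d-1$. Then
\[ h(u)-\lambda\cdot u\ge\min_{y\in[0,1]}\big(h(y\mathbf1)-y\lambda\cdot\mathbf1\big),\qquad u\in\cU. \]
\end{proposition}

The next lemma will let us use \eqref{sorted} for several values of $j$ at the same point.

\begin{lemma}\label{l:trace}
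Let $g\colon\R^{b+1}\to\R$ be a Lipschitz submodular function of $(v_0,\ldots,v_b)$, where $b\ge1$. Let $v(c,r)$ be an affine map with coordinates $v_i(c,r)=v_i^*+c-(b-i)r$. Let $\zeta$ be uniformly distributed on $[0,\omega]^b\times\{0\}$, where $\omega>0$. If $y\in\R^{b+1}$ and $y_i=0$, then
\[ \mathbb E_\zeta\int_{[0,1]^2}\big|\partial_ig(v(c,r)+\zeta+y)-\partial_ig(v(c,r)+\zeta)\big|\,dc\,dr\lesssim_b\operatorname{Lip}(g)\,|y|. \]
\end{lemma}

\begin{proof}
The map $(c,r,\zeta)\mapsto v(c,r)+\zeta$ is affine and onto $\R^{b+1}$, so preimages of null sets are null. Mollification preserves submodularity, and the derivatives of the mollified functions converge boundedly almost everywhere. We may therefore assume that $g$ is smooth.

Fix $a\in\R^{b+1}$. Put $k_i:=b-i$ and $g_i(c,r):=\partial_ig(v(c,r)+a)$. On these functions, $\partial_c$ acts as $\sum_l\partial_l$, and $\partial_r$ acts as $-\sum_lk_l\partial_l$. Consequently
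\[ \partial_c\Big(\sum_ik_i^2g_i\Big)+\partial_r\Big(\sum_ik_ig_i\Big)=\sum_{i,l}(k_i^2-k_ik_l)\,\partial_i\partial_lg=\sum_{i<l}(k_i-k_l)^2\,\partial_i\partial_lg. \]
The pure second derivatives have cancelled, and every remaining term is non-positive. Integrating over $[0,1]^2$ and using $|g_i|\le\operatorname{Lip}(g)$ on the boundary, we obtain
\[ \int_{[0,1]^2}\sum_{i<l}|\partial_i\partial_lg(v(c,r)+a)|\,dc\,dr\lesssim_b\operatorname{Lip}(g), \]
uniformly in $a$. Since $y_i=0$, the derivative of $\partial_ig$ in the direction $y$ involves only mixed derivatives. Apply the last bound with $a=\zeta+\sigma y$, and integrate over $\sigma\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:min}]
Put $H(u):=h(u)-\lambda\cdot u$, and let $u^*$ minimise $H$ on $\cU$. It suffices to show that all the gaps of $u^*$ vanish. Suppose instead that the largest gap $X$ is positive. By unimodality, there are $p<q$ such that $x_j(u^*)=X$ exactly for $p<j\le q$.

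From now on only the coordinates $u_p,\ldots,u_q$ will vary, and the others keep their values in $u^*$. Differentiability refers to these $q-p+1$ variables. Fix $\tau\in(0,1)$ such that
\begin{equation}\label{tau} \tau<\lambda_j\quad\text{and}\quad\lambda_{j-1}+3\tau\le\min\{1,\lambda_j+s\},\qquad1\le j\le d-1. \end{equation}
Fix $R>0$ small in terms of $u^*$ and $d$, and let $0<\omega<c_0<R/2$. Implicit constants depend only on $d$ and $\operatorname{Lip}(h)$.

\emph{Step 1: a lower bound for $\partial_qh$.} For $0\le c\le c_0$, the point $u^*+c\e_q$ lies in $\cU$, so $H(u^*+c\e_q)\ge H(u^*)$. Hence the set
\[ \mathcal C:=\{c\in(0,c_0):\partial_qh(u^*+c\e_q)\text{ exists and is at least }\lambda_q\} \]
has positive Lebesgue measure. By submodularity,
\begin{equation}\label{excess} \partial_qh(v)\ge\lambda_q\quad\text{if }v_q=u_q^*+c\text{ with }c\in\mathcal C,\text{ and }v_i\le u_i^*\text{ for }p\le i<q, \end{equation}
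provided that the derivative exists.

\emph{Step 2: a family of paths.} For $c\in\mathcal C$ and $r\in[2c_0,R]$, define $u(c,r)$ by
\[ u_i(c,r):=u_i^*+c-(q-i)r,\qquad p\le i\le q. \]
The gaps of $u(c,r)$ with indices $p+1,\ldots,q$ equal $X-r$. The gaps with indices $p$ and $q+1$, when these exist, have increased by $O(R)$, and the others are unchanged. Since $R$ is small, $u(c,r)\in\cU$.

Let $\zeta$ be a random vector whose coordinates $\zeta_p,\ldots,\zeta_{q-1}$ are independent and uniform on $[0,\omega]$, the others being zero. Put $v:=u(c,r)+\zeta$. Then $v_q=u_q^*+c$ and $v_i<u_i^*$ for $p\le i<q$, so \eqref{excess} applies to $v$.

For $p<j\le q$, define a vector $y^j$, supported on the coordinates $p,\ldots,q$, by
\[ y^j_i:=-3\omega(j-1-i)\quad(p\le i\le j-1),\qquad y^j_i:=3\omega(i-j)\quad(j\le i\le q). \]
Adding $y^j$ fixes the coordinates $j-1$ and $j$, and decreases each gap with index in $\{p+1,\ldots,q\}\setminus\{j\}$ by $3\omega$. Before this shift, these gaps and the $j$th one were within $\omega$ of $X-r$. So $v+y^j$ is ordered, its $j$th gap is strictly the largest, and $0<v_j<v_{j-1}<1$. Thus \eqref{sorted} holds at $v+y^j$ for almost every $(c,r,\zeta)$.

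Define the error
\[ \mathcal E(v):=\sum_{j=p+1}^q\ \sum_{i\in\{j-1,j\}}|\partial_ih(v+y^j)-\partial_ih(v)|. \]
Extend $h$ to all real values of $u_p,\ldots,u_q$ by composing each coordinate with $y\mapsto[y]$. The extension is Lipschitz and submodular, so Lemma \ref{l:trace} gives
\begin{equation}\label{error} \mathbb E_\zeta\int_{\mathcal C}\int_{2c_0}^R\mathcal E(v)\,dr\,dc\lesssim\omega. \end{equation}

\emph{Step 3: propagating the lower bound.} We claim that, for almost every $(c,r,\zeta)$,
\begin{equation}\label{chain} \mathcal E(v)\le\tau\quad\Longrightarrow\quad\partial_ih(v)\ge\lambda_i+\tau\quad\text{for all }p\le i<q. \end{equation}
Indeed, let $p<j\le q$ and suppose that $\partial_jh(v)\ge\lambda_j$. For $j=q$ this is \eqref{excess}. Then $\partial_jh(v+y^j)\ge\lambda_j-\tau>0$. By \eqref{sorted} and \eqref{tau},
\[ \partial_{j-1}h(v)\ge\partial_{j-1}h(v+y^j)-\tau\ge\min\{1,\lambda_j+s\}-2\tau\ge\lambda_{j-1}+\tau. \]
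So \eqref{chain} follows by downward induction on $j$.

\emph{Step 4: integrating along the paths.} By \eqref{chain}, almost everywhere,
\[ \frac{d}{dr}H(u(c,r)+\zeta)=-\sum_{i=p}^{q-1}(q-i)\big(\partial_ih(v)-\lambda_i\big)\le-\tau+O(\mathcal E(v)/\tau). \]
Integrate over $r\in[2c_0,R]$, and average over $c\in\mathcal C$ and $\zeta$. At the endpoints we have
\[ H(u(c,R)+\zeta)\ge H(u^*)-O(\omega)\quad\text{and}\quad H(u(c,2c_0)+\zeta)\le H(u^*)+O(c_0), \]
the first because $u(c,R)\in\cU$, and the second by the Lipschitz property. Together with \eqref{error}, this yields
\[ \tau(R-2c_0)\lesssim c_0+\frac{\omega}{\tau|\mathcal C|}. \]
The set $\mathcal C$ does not depend on $\omega$. Letting $\omega\to0$ and then $c_0\to0$ gives $\tau R\le0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Write $\Phi:=\Phi_m(t,s)$ and suppose that the theorem fails for some $\eta>0$. Then there are a sequence of scales $\delta\to0$, measures $\mu$ and sets $G$ such that $(\mu\times\nu)(G)\ge\delta^{o(1)}\mu(W)$, while \eqref{conclusion} fails for every $\theta$. We omit the index of the sequence and pass to subsequences freely.

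Since $G\ne\emptyset$, the failure of \eqref{conclusion} gives $\delta^d\le\mu(W)\lesssim1$. We may therefore assume that $\mu(W)=\delta^{\kappa+o(1)}$ for some $\kappa\in[0,d]$. Put $\bar\mu:=\mu/\mu(W)$ and $\PP:=\bar\mu\times\nu$.

\subsection{A branching function in $d$ variables}

\begin{lemma}\label{l:h}
Along a subsequence, there are Borel sets $E\subset G$ with $\PP(E)\ge\delta^{o(1)}$, and a Lipschitz, non-decreasing, submodular function $h\colon[0,1]^d\to\R$, such that
\begin{equation}\label{h} \bar\mu(\cQ^\theta_u(w))=\delta^{h(u)+o(1)}, \end{equation}
uniformly for $(w,\theta)\in E$ and $u\in[0,1]^d$. Moreover,
\begin{equation}\label{bounds} h(y\mathbf1)\ge ty-\kappa\quad(0\le y\le1)\qquad\text{and}\qquad h(\e_0+\ldots+\e_{m-1})\le\Phi-\eta-\kappa. \end{equation}
\end{lemma}

We will often use Markov's inequality in the following form. If $Y\ge0$ and $\int Y\,d\PP\le\delta^{-o(1)}$, then $Y\le\delta^{-o(1)}$ on all but a vanishing proportion of $E$. We apply it to the integrands in Lemma \ref{l:partitions}, with partitions that depend on $\theta$.

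\begin{proof}[Proof of Lemma \ref{l:h}]
Let $\ell_u(w,\theta):=\log\bar\mu(\cQ^\theta_u(w))/\log\delta$. The finest partition $\cQ^\theta_{\mathbf1}$ has at most $\delta^{-C}$ atoms, for a constant $C$. So, outside a set of $\PP$-measure $\delta$, all the functions $\ell_u$ take values in $[0,C+1]$.

Enumerate the rational points of $[0,1]^d$. For the first $k$ of them, pigeonhole the values of $\ell_u$ to accuracy $1/k$, where $k\to\infty$ so slowly that $((C+1)k)^k=\delta^{-o(1)}$. After passing to a subsequence, we obtain $E$ and numbers $h(u)$ such that \eqref{h} holds uniformly on $E$ for each rational $u$.

Clearly $h$ is non-decreasing. Each atom of $\cQ^\theta_u$ contains $\lesssim\delta^{-an^i}$ atoms of $\cQ^\theta_{u+a\e_i}$, so Lemma \ref{l:partitions}(i) gives $h(u+a\e_i)\le h(u)+an^i$. The partitions $\cQ^\theta_u$ and $\cQ^\theta_v$ refine $\cQ^\theta_{u\wedge v}$, and their common refinement is $\cQ^\theta_{u\vee v}$. So Lemma \ref{l:partitions}(ii) gives submodularity. Extend $h$ to $[0,1]^d$ by continuity. Since $\ell_u$ is monotone in $u$, \eqref{h} then holds uniformly in $u$.

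By \eqref{cinematic}, the atoms of $\cQ^\theta_{y\mathbf1}$ have diameter $\lesssim\delta^y$, and hence $\bar\mu$-measure $\lesssim\delta^{ty}/\mu(W)$. This is the first inequality in \eqref{bounds}.

For the second, let $u=\e_0+\ldots+\e_{m-1}$. As \eqref{conclusion} fails, each $\theta$-section of $E$ meets $\lesssim\delta^{\eta-\Phi}\mu(W)$ atoms of $\cQ^\theta_u$. By \eqref{h} and Fubini's theorem, $\delta^{o(1)}\le\PP(E)\le\delta^{\eta-\Phi+\kappa+h(u)-o(1)}$.
\end{proof}

\subsection{The differential inequality}

\begin{proposition}\label{p:sorted}
The function $h$ is $s$-sorted.
\end{proposition}

\begin{proof}
Fix $u$ and $j$ as in Definition \ref{d:sorted}, with $\partial_jh(u)>0$. Write $x:=x_j(u)$ and
\[ T:=\partial_{j-1}h(u)+\partial_jh(u)>0,\qquad\Psi:=\min\{T,\tfrac12(T+s),1\}. \]
In case (S) we have $s=1$, so $\Psi=\min\{T,1\}$. In case (R) we have $n=1$, so $T\le2$. It suffices to prove that $\partial_{j-1}h(u)\ge\Psi$. Indeed, $\partial_{j-1}h(u)<T$, and the inequality $\partial_{j-1}h(u)\ge\frac12(T+s)$ says that $\partial_{j-1}h(u)\ge\partial_jh(u)+s$.

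Fix $\eta'>0$. In case (S), let $\epsilon\in(0,1)$ be given by Lemma \ref{l:vector} with the parameters $\min\{T,1\},\beta,\eta'$ and $A=n^{j-1}$. In case (R), let it be given by Theorem \ref{t:input}(b) with the parameters $T,s,\eta'$.

Put $\e:=\e_{j-1}+\e_j$, and use the conventions $u_d:=u_{d-1}$ and $x_d(u):=0$. Every sufficiently small $r>0$ satisfies $u_{j-1}+r\le1$,
\begin{equation}\label{r} r\le x-x_{j+1}(u),\qquad\text{and}\qquad h(u+a\e)-h(u)\ge Ta-\epsilon r/4\quad(0\le a\le r). \end{equation}
Fix such an $r$. Let $\rho:=\delta^r$ and $\Delta:=\delta^{u_{j-1}}/\delta^{u_j}\sim\delta^x$.

\emph{Step 1: local coordinates.} Given $\theta$, let $I\in\cD_\Delta$ and $J\in\cD_{\rho\Delta}$ be the cubes containing it, and let $\theta_I,\theta_J$ be their lower left corners. Put $\vartheta_J:=(\theta_J-\theta_I)/\Delta$.

On an atom $Q\in\cQ^{\theta_I}_u$, the pair $(D^{j-1}f_w(\theta_I),D^jf_w(\theta_I))$ lies in a fixed product of two dyadic cubes, of sides $\delta^{u_{j-1}}$ and $\delta^{u_j}$. Rescale both to unit cubes, and denote the rescaled pair by $\psi(w)=(\psi'(w),\psi''(w))$. We regard $\psi''(w)$ as an $n^{j-1}\times n$ matrix.

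Let $w,w'\in Q$ and $\phi=f_w-f_{w'}$. By Lemma \ref{l:box}, $|D^{j+1}\phi|\lesssim\delta^{u_{j+1}}$ on $I$. By \eqref{r},
\[ \Delta^2\delta^{u_{j+1}}\sim\delta^{u_{j-1}+x-x_{j+1}(u)}\lesssim\rho\,\delta^{u_{j-1}}. \]
Taylor's formula at $\theta_I$ therefore gives
\begin{equation}\label{linear} \delta^{-u_{j-1}}D^{j-1}\phi(\theta)=\big(\psi'(w)-\psi'(w')\big)+\big(\psi''(w)-\psi''(w')\big)\vartheta_J+O(\rho). \end{equation}

\emph{Step 2: masses of atoms.} We refine $\cQ^{\theta_I}_u$ in two ways.

First, for $0\le a\le r$, let $\cP_a$ be obtained by splitting each atom according to the dyadic $\delta^a$-cube containing $\psi(w)$. This partition is comparable to $\cQ^{\theta_I}_{u+a\e}$. By \eqref{r}, the vector $u+a\e$ satisfies the hypotheses of Lemma \ref{l:box}. So $\cP_a$ is also comparable to $\cQ^\theta_{u+a\e}$.

Second, let $\cP'$ be obtained by splitting each atom according to the dyadic $\rho$-cube containing $\psi'(w)+\psi''(w)\vartheta_J$. Each atom of $\cQ^\theta_{u+r\e_{j-1}}$ meets $O(1)$ atoms of $\cQ^{\theta_I}_u$, by Lemma \ref{l:box}. By \eqref{linear}, it then meets $O(1)$ atoms of $\cP'$.

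There are only $O(\log(1/\delta))$ distinct partitions $\cP_a$. Apply Lemma \ref{l:partitions}(i) and \eqref{h}. After removing a vanishing proportion of $E$, every $(w,\theta)\in E$ satisfies
\begin{equation}\label{masses} \bar\mu(\cP_a(w))=\delta^{h(u+a\e)+o(1)}\quad(0\le a\le r),\qquad\bar\mu(\cP'(w))\ge\delta^{h(u+r\e_{j-1})+o(1)}. \end{equation}
By Lemma \ref{l:local}, applied with $\epsilon/2$, we may also assume that $\theta$ lies in a cube of a good family for every $(w,\theta)\in E$.

\emph{Step 3: a Furstenberg configuration.} Consider the sets $Q\times\cup\cJ$, where $\cJ$ is a good family, $I$ is the $\Delta$-cube containing it, and $Q\in\cQ^{\theta_I}_u$. They are disjoint and cover $E$. So we can fix one of them, of positive measure, in which $E$ has relative $\PP$-measure $\sigma\ge\delta^{o(1)}$. By \eqref{masses} with $a=0$, we have $\bar\mu(Q)=\delta^{h(u)+o(1)}$.

For a dyadic $\rho$-cube $p$ in the range of $\psi$, let $Q_p:=Q\cap\psi^{-1}(p)$, and let $\cJ(p)$ consist of the cubes $J\in\cJ$ such that $Q_p\times J$ meets $E$. Let
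\[ P:=\{p:|\cJ(p)|\ge\sigma|\cJ|/4\}. \]
The cubes of $\cJ$ have equal measure up to a factor $2$. Hence the cubes $p\notin P$ account for at most half of $E\cap(Q\times\cup\cJ)$, and
\[ \sum_{p\in P}\bar\mu(Q_p)\ge\tfrac12\sigma\bar\mu(Q). \]
By \eqref{masses} with $a=r$, the terms of this sum are equal up to factors $\delta^{o(1)}$. Let $S$ be a dyadic $\delta^a$-cube containing a member of $P$, where $0\le a\le r$. Then \eqref{masses} and \eqref{r} show that
\[ \frac{|\{p\in P:p\subset S\}|}{|P|}\le\delta^{-o(1)}\frac{\bar\mu(Q\cap\psi^{-1}(S))}{\bar\mu(Q)}=\delta^{h(u+a\e)-h(u)-o(1)}\le\rho^{-\epsilon/2}\delta^{Ta}. \]
Thus $P$ is a Frostman $(\rho,T,\rho^{-\epsilon})$-set, and hence also a Frostman $(\rho,\min\{T,1\},\rho^{-\epsilon})$-set.

For each $p\in P$, choose $M:=\lceil\sigma|\cJ|/4\rceil$ cubes of $\cJ(p)$, and let $\Theta(p)$ be their images under the map rescaling $I$ to $[0,1)^n$. The corners of these images are the points $\vartheta_J$. Since $\sigma\ge\delta^{o(1)}$, Lemma \ref{l:local}(ii) shows that $\Theta(p)$ is $(\rho,\beta,\rho^{-\epsilon})$-spread out in case (S), and a Frostman $(\rho,s,\rho^{-\epsilon})$-set in case (R). By the choice of $\epsilon$, the set $F$ in \eqref{F} satisfies
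\begin{equation}\label{lower} |F|_\rho\ge\rho^{\eta'-\Psi}M\ge\delta^{o(1)}\rho^{\eta'-\Psi}|\cJ|. \end{equation}

\emph{Step 4: an upper bound for $|F|_\rho$.} Fix $J\in\cJ$, which determines $\cP'$. If $J\in\cJ(p)$, there is $(w,\theta)\in E$ with $w\in Q_p$ and $\theta\in J$. Then $p'+p''\vartheta_J$ lies within $O(\rho)$ of $\psi'(w)+\psi''(w)\vartheta_J$. The atom $\cP'(w)\subset Q$ obeys the lower bound in \eqref{masses}, and $Q$ contains at most $\delta^{h(u)-h(u+r\e_{j-1})-o(1)}$ atoms that large. Summing over $J$,
\[ |F|_\rho\le\delta^{h(u)-h(u+r\e_{j-1})-o(1)}|\cJ|. \]
Comparing with \eqref{lower} and letting $\delta\to0$ gives $h(u+r\e_{j-1})-h(u)\ge r(\Psi-\eta')$. Now let $r\to0$, and then $\eta'\to0$.
\end{proof}

\subsection{Conclusion of the proof}
Let $z$ be as in \eqref{Phi}. For $\xi\in(0,1)$, put
\[ \lambda_i:=(1-\xi)[z-is]+\xi/2,\qquad0\le i\le d-1. \]
Then $\lambda\in(0,1)^d$ and $\lambda_{j-1}-\lambda_j\le(1-\xi)s<s$. Also, $\lambda\cdot\mathbf1=t+O(\xi)$ and $\lambda_0+\ldots+\lambda_{m-1}=\Phi+O(\xi)$.

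The vector $u=\e_0+\ldots+\e_{m-1}$ is ordered and has a single non-zero gap, so it lies in $\cU$. By Lemma \ref{l:h} and Proposition \ref{p:sorted}, we may apply Proposition \ref{p:min}. With the first inequality in \eqref{bounds}, it gives
\[ h(u)\ge\Phi+\min_{y\in[0,1]}\big(h(y\mathbf1)-ty\big)-O(\xi)\ge\Phi-\kappa-O(\xi). \]
For small $\xi$, this contradicts the second inequality in \eqref{bounds}. Theorem \ref{t:main} is proved. \qed

\section{Deducing the other results from Theorem \ref{t:main}}\label{s:deduce}

\begin{proof}[Proof of Theorems \ref{t:curve}, \ref{t:manifold} and \ref{t:exact}]
Let $f_w(\theta):=w\cdot\gamma(\theta)$ for $w$ in the unit cube $W$. By compactness, this is a cinematic family of order $d$. For Theorem \ref{t:manifold}, we take $d:=k+1$ and $m:=1$. The upper bounds for the dimension are trivial.

In Theorems \ref{t:curve} and \ref{t:manifold}, hypothesis (S) holds. In Theorem \ref{t:exact}, Egorov's theorem covers $\nu$-almost every point by countably many compact sets of positive measure on which $\log\nu(B(\theta,r))/\log r\to s$ uniformly. The normalised restriction of $\nu$ to each of them satisfies (R). So we may assume that (S) or (R) holds.

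Fix $0<t<\min\{\Hd K,d\}$ and $\eta>0$, and write $\Phi:=\Phi_m(t,s)$. After translating $K$, Frostman's lemma provides a measure $\mu\ne0$ on $K\cap W$ with $\mu(B(w,r))\le r^t$ for all $w$ and $r$.

For dyadic $\delta$, let $G^\delta$ consist of the pairs $(w,\theta)$ such that the dyadic $\delta$-cube containing $\Pi^m_\theta(w)$ has $\Pi^m_\theta\mu$-measure at least $\delta^{\Phi-2\eta}$. For each $\theta$ there are at most $\delta^{2\eta-\Phi}\mu(W)$ such cubes. So \eqref{conclusion} fails for $G^\delta$, and Theorem \ref{t:main} gives $(\mu\times\nu)(G^\delta)<\delta^\epsilon\mu(W)$ for all small $\delta$.

By the Borel-Cantelli lemma and Fubini's theorem, the following holds for $\nu$-almost every $\theta$: the measure $\Pi^m_\theta\mu$ has lower dyadic local dimension at least $\Phi-2\eta$ almost everywhere. The mass distribution principle gives $\Hd\Pi^m_\theta(K)\ge\Phi_m(t,s)-2\eta$. Finally, let $\eta\to0$ and $t\to\min\{\Hd K,d\}$ along sequences, and recall that $\Phi_m(t,1)=\min\{t,m\}$.
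\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ABC}]
Let $f_w(c):=w_0+cw_1+\ldots+c^{d-1}w_{d-1}$ for $w\in W:=[0,1]^d$, and let $2\epsilon$ be the constant from Theorem \ref{t:main}, case (S), with $m=t=1$. Let $\mu$ be $\delta$ times the counting measure on $\mathbf A$. For $r\ge\delta$,
\[ \mu(B(w,r))\le\delta(r/\delta)^{\alpha_0+\ldots+\alpha_{d-1}}\le r. \]
Suppose that the conclusion fails for a set of parameters $c$ of $\nu$-measure greater than $\delta^\epsilon$. For each of them, let $G_c$ be the first subset of $\mathbf A$ witnessing the failure, in a fixed ordering of the finitely many subsets. Then $G:=\bigcup_cG_c\times\{c\}$ is a Borel set with $(\mu\times\nu)(G)\ge\delta^{2\epsilon}\mu(W)$. Theorem \ref{t:main} yields one such $c$ with
\[ |\{f_a(c):a\in G_c\}|_\delta\ge\delta^{\eta-1}\mu(W)=\delta^\eta|\mathbf A|, \]
contrary to the choice of $G_c$.
\end{proof}

\begin{thebibliography}{99}

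\bibitem{BH} T.~B\'enard and W.~He. Multislicing and effective equidistribution for random walks on some homogeneous spaces. arXiv:2409.03300, 2024.

\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang and D.~Zakharov. Spread-out Furstenberg sets II: general configurations and fractal restricted projections. arXiv:2610.13682, 2026.

\bibitem{CL} M.~G.~Crandall and P.-L.~Lions. Viscosity solutions of Hamilton-Jacobi equations. \emph{Trans. Amer. Math. Soc.}, 277:1--42, 1983.

\bibitem{FLO} K.~F\"assler, J.~Liu and T.~Orponen. On the Hausdorff dimension of circular Furstenberg sets. arXiv:2305.11587, 2023.

\bibitem{FO} K.~F\"assler and T.~Orponen. On restricted families of projections in $\R^3$. \emph{Proc. Lond. Math. Soc.}, 109:353--381, 2014.

\bibitem{GGGHMW} S.~Gan, S.~Guo, L.~Guth, T.~L.~J.~Harris, D.~Maldague and H.~Wang. On restricted projections to planes in $\R^3$. \emph{Amer. J. Math.}, 148(4):915--960, 2026.

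\bibitem{GGW} S.~Gan, S.~Guo and H.~Wang. A restricted projection problem for fractal sets in $\R^n$. \emph{Camb. J. Math.}, 12, 2024.

\bibitem{GGM} S.~Gan, L.~Guth and D.~Maldague. An exceptional set estimate for restricted projections to lines in $\R^3$. \emph{J. Geom. Anal.}, 34, 2024.

\bibitem{GHORT} J.~Green, T.~L.~J.~Harris, Y.~Ou, K.~Ren and S.~Tammen. Incidence bounds related to circular Furstenberg sets. arXiv:2502.10686, 2025.

\bibitem{HS} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.}, 175:1001--1059, 2012.

\bibitem{KOV} A.~K\"aenm\"aki, T.~Orponen and L.~Venieri. A Marstrand-type restricted projection theorem in $\R^3$. \emph{Amer. J. Math.}, 147, 2025.

\bibitem{KM} R.~Kaufman and P.~Mattila. Hausdorff dimension and exceptional sets of linear transformations. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 1:387--392, 1975.

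\bibitem{Or2} T.~Orponen. Approximate incidence geometry in the plane. \emph{Res. Math. Sci.}, 12(65), 2025.

\bibitem{Or} T.~Orponen. Asymmetric sum-product theorems for Katz-Tao sets. arXiv preprint, 2025.

\bibitem{OS} T.~Orponen and P.~Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. \emph{J. Amer. Math. Soc.}, 39(3):857--913, 2026.

\bibitem{OS2} T.~Orponen and P.~Shmerkin. Spread-out Furstenberg sets I: the sticky case. arXiv:2610.13677, 2026.

\bibitem{PYZ} M.~Pramanik, T.~Yang and J.~Zahl. A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\R^3$. arXiv:2207.02259, 2022.

\bibitem{RW} K.~Ren and H.~Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819, 2023.

\bibitem{Xie} X.~Xie. Falconer estimate for circular and cinematic Furstenberg problem. arXiv:2610.35213, 2026.

\end{thebibliography}

\end{document}
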